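\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Cl}{Claim}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Qu}[Thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Hyperbolic 3-manifolds that expand in all degrees]
{Hyperbolic 3-manifolds that expand in all degrees and the
zero-in-the-spectrum question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed hyperbolic 3-manifold with an infinite tower of finite
regular covers on which the spectrum of the Laplacian on 1-forms is bounded
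away from $0$. These covers are rational homology spheres with a uniform
spectral gap in every degree. The limit of the tower is a complete hyperbolic
3-manifold of positive injectivity radius whose Laplacian on $L^2$ forms is
invertible in every degree. So the zero-in-the-spectrum question has a negative
answer in dimension 3, the lowest dimension in which this is possible.
\end{abstract}

\maketitle

\section{Introduction}

Connected graphs of bounded degree and growing size form an expander when the
first positive eigenvalue of their Laplacian stays away from $0$. A Riemannian
manifold has a Laplacian $\Delta=dd^*+d^*d$ on forms of each degree, and one
would like to have manifolds that expand in all degrees at once. In dimension 3
this is governed by a single number.

\begin{Def}
For a complete Riemannian manifold $M$ let $\lambda(M)$ be the bottom of the
spectrum of $\Delta$ on all $L^2$ 1-forms, harmonic ones included. Let $M_n$ be
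closed connected oriented Riemannian 3-manifolds with volumes tending to
infinity, with uniformly bounded curvature and with injectivity radii bounded
away from $0$. We call the sequence a \textit{Hodge expander} if
$\inf_n\lambda(M_n)>0$.
\end{Def}

The members of such a sequence have no harmonic 1-forms, so they are rational
homology spheres. Since $\Delta$ commutes with $d$ and with the Hodge star,
every eigenvalue of $M_n$ in every degree is at least $\lambda(M_n)$, apart from
those of the constants and of the volume form. So the definition asks for two
gaps, one on functions and one on coexact 1-forms.

The gap on functions is well understood. By the inequalities of Cheeger and
Buser \cite{Bu} it amounts to a linear isoperimetric inequality, and one obtains
it by modelling the manifold on an expander graph (see e.g.\ \cite{Br}).
Papasoglu and Swenson \cite{PS} thicken an expander graph to a handlebody, kill
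its cycles by attaching thickened discs, and double the result. In this way they
get 3-spheres that are hard to cut. Adiprasito, Lackenby, Souto and Yashfe
\cite{ALSY} showed that there are such spheres with bounded geometry.

Less is known about coexact 1-forms. Their small eigenvalues are an obstacle in
the study of the growth of torsion homology \cite{BV}, they are tied to the
areas of surfaces bounding closed geodesics \cite{LS}, and they are needed for
the Seiberg--Witten equations to have irreducible solutions \cite{LL}.
Answering a question of Lin and Lipnowski, Abdurrahman, Adve, Giri, Lowe and
Zung \cite{AAGLZ} constructed hyperbolic homology spheres of growing volume with
a uniform gap on coexact 1-forms. Their construction does not give a gap on
functions. Zung \cite{Zu} then constructed 3-manifolds with good isoperimetric
constants in all dimensions simultaneously, with bounds that deteriorate slowly
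as the volume grows. These works leave open whether Hodge expanders exist,
hyperbolic or not.

We show in section 3 that they do, and that one may take them to be a tower of
regular covers of a single closed hyperbolic 3-manifold.

There is an older form of the problem for open manifolds. The
zero-in-the-spectrum question, which goes back to Gromov and was formulated in
general by Lott \cite{Lo1}, asks whether on every complete Riemannian manifold
$0$ lies in the spectrum of $\Delta$ on $L^2$ forms of some degree. Lott
\cite{Lo1}, \cite{Lo2} showed that the answer is yes for topologically tame
hyperbolic 3-manifolds. Farber and Weinberger \cite{FW} found counterexamples
among the universal covers of closed manifolds of each dimension $n\geq 6$ (see
also \cite{HRS}). The infinite cover determined by our tower is a counterexample
of dimension 3. It is hyperbolic and it has a cocompact group of isometries.

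Neither of our results has an analogue in dimension 2. A closed hyperbolic
surface has many harmonic 1-forms, and $0$ is in the spectrum of every complete
surface \cite{Lo1}.

We start from the construction of \cite{PS}, and we apply it to the Schreier
graphs of a group $\Gamma$ with Kazhdan's property (T). The double of the
thickened graph has a gap on functions, but each cycle of the graph carries a
harmonic 1-form. To keep the geometry bounded we operate only on the short
cycles given by the relations of $\Gamma$. We cannot turn the fundamental group
into $\Gamma$, since an infinite 3-manifold group never has property (T)
\cite{Fu}. Instead we perform Dehn surgery on the relations, with large
coefficients that all have the same sign. We show in section 2 that, as far as
cocycles with values in Hilbert spaces are concerned, this has the same effect
as imposing the relations.

The closest precedent for this step is the work of Cooper and Long \cite{CL},
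who used equivariant Dehn surgery to make any given finite group act freely on a
rational homology 3-sphere. What is added here is that one surgery works for all
orthogonal representations of an infinite group, and this uniformity is what
produces the gap. Infinite towers of hyperbolic rational homology spheres were
constructed by Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE}.
Their injectivity radii tend to infinity, which rules out a gap (see section 4).

\section{Manifolds modelled on a presentation}

All our Hilbert spaces are real, and a \textit{representation} is an action on a
Hilbert space by linear isometries.

\begin{Def}
Let $\cH$ be a representation of a group $G$. A \textit{cocycle} is a map
$b:G\to\cH$ such that $b(xy)=b(x)+xb(y)$ for all $x,y\in G$. It is a
\textit{coboundary} if $b(x)=xv-v$ for some $v\in \cH$.
\end{Def}

We will use two elementary facts. On a free group the values of a cocycle on a
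basis can be prescribed arbitrarily. If $K$ is a normal subgroup of $G$ that
acts trivially on $\cH$, then
\begin{equation}\label{conj}
b(yy')=b(y)+b(y'),\qquad b(xyx^{-1})=xb(y)\qquad (y,y'\in K,\ x\in G).
\end{equation}
In particular a cocycle that vanishes on a set of normal generators of $K$
factors through $G/K$.

We also need two theorems about 3-manifolds. The first is that every non-empty
link in a closed connected orientable 3-manifold is homotopic to a link whose
complement has a complete hyperbolic metric of finite volume. This is
\cite[Thm 1.1]{My} combined with Thurston's hyperbolization of Haken manifolds.
The second is Thurston's Dehn surgery theorem \cite{Th}: for such a link, once
finitely many slopes are excluded on each component, all the remaining Dehn
surgeries give hyperbolic manifolds.

We describe now the construction. Let
$$\Gamma=\langle a_1,\dots,a_g\mid w_1,\dots,w_r\rangle,\qquad g,r\geq 1,$$
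be any finitely presented group and let $F$ be the free group on
$a_1,\dots,a_g$. We take a 3-ball with $2g$ disjoint discs on its boundary and
we identify these discs in pairs, one pair for each generator, to get an
orientable handlebody. Let $D$ be its double, with a fixed orientation. Then
$\pi_1(D)=F$. The cover of $D$ that corresponds to a subgroup
$\Lambda\leq\Gamma$ is the double of a handlebody with one ball for each vertex
of the Schreier graph of $\Lambda$ and one disc for each edge. This handlebody
is the thickened graph of \cite{PS}.

We pick a link $L_1\cup\dots\cup L_r$ in $D$, with hyperbolic complement, such
that $L_i$ is freely homotopic to $w_i$. Let $X$ be the complement of an open
tubular neighborhood of this link and let $T_1,\dots,T_r$ be the boundary tori
of $X$, with the boundary orientation. On $T_i$ we pick a longitude $\ell_i$,
that is, a simple closed curve homotopic to $L_i$ in its tubular neighborhood.
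We orient the meridian $m_i$ so that
$$m_i\cdot \ell_i=+1\ \text{ on } T_i,\qquad i=1,\dots,r.$$
For a positive integer $k$ let $N_k$ be the closed oriented manifold obtained
from $X$ by gluing a solid torus to each $T_i$, so that the curve $km_i+\ell_i$
bounds a disc.

We join the tori to a base point by paths and we regard $m_i,\ell_i$ as
commuting elements of $G=\pi_1(X)$. By van Kampen's theorem
$$F=G/\langle\!\langle m_i\rangle\!\rangle,\qquad
\Gamma=G/\langle\!\langle m_i,\ell_i\rangle\!\rangle,\qquad
\pi_1(N_k)=G/\langle\!\langle m_i^k\ell_i\rangle\!\rangle,$$
where $i$ runs from $1$ to $r$. So $\pi_1(N_k)$ maps onto $\Gamma$, and every
representation of $\Gamma$ is also a representation of $G$, of $F$ and of
$\pi_1(N_k)$.

\begin{Prop}\label{surgery}
There is a $k_0$ such that the following holds for all $k\geq k_0$. The manifold
$N_k$ is hyperbolic, and for every representation $\cH$ of $\Gamma$ every
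cocycle $\pi_1(N_k)\to\cH$ factors through $\Gamma$.
\end{Prop}

\begin{proof}
The slopes $km_i+\ell_i$ are distinct for distinct $k$, so $N_k$ is hyperbolic
for all large $k$.

Let $\cH$ be a representation of $\Gamma$. For a cocycle $b:G\to\cH$ we write
$$b(m)=(b(m_1),\dots,b(m_r)),\qquad b(\ell)=(b(\ell_1),\dots,b(\ell_r)).$$
These are vectors of the Hilbert space $\cH^r$. The first lemma is the usual
reciprocity law on the boundary of a 3-manifold.

\begin{Lem}\label{recip}
For any two cocycles $b,b':G\to\cH$ we have
$$\langle b(m),b'(\ell)\rangle=\langle b(\ell),b'(m)\rangle .$$
\end{Lem}

\begin{proof}
Set $\omega(x,y)=\langle b(x),xb'(y)\rangle$. Expanding by the cocycle identity
we get
\begin{multline*}
\omega(y,z)-\omega(xy,z)+\omega(x,yz)-\omega(x,y)\\
=\langle b(y),yb'(z)\rangle-\langle xb(y),xyb'(z)\rangle=0 .
\end{multline*}
So $\omega$ defines a class in $H^2(G;\R)$, which we pull back to $H^2(X;\R)$.
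Since $m_i\cdot\ell_i=+1$, the image of $[T_i]$ in $H_2(G)$ is represented in
the bar complex by $[m_i|\ell_i]-[\ell_i|m_i]$, up to a sign convention that
does not depend on $i$. The elements $m_i,\ell_i$ act trivially on $\cH$, so the
value of $\omega$ on this cycle is
$$\langle b(m_i),b'(\ell_i)\rangle-\langle b(\ell_i),b'(m_i)\rangle .$$
These values add up to $0$, because $\sum_i[T_i]=[\bd X]=0$ in $H_2(X)$.
\end{proof}

We fix elements $\tilde a_1,\dots,\tilde a_g$ of $G$ that map to the basis
$a_1,\dots,a_g$ of $F$.

\begin{Lem}\label{bound}
There is a constant $C$, independent of $\cH$, such that every cocycle
$e:G\to\cH$ that vanishes at $\tilde a_1,\dots,\tilde a_g$ satisfies
$$\|e(\ell)\|\leq C\|e(m)\| .$$
\end{Lem}

\begin{proof}
The kernel of $G\to F$ is normally generated by the meridians. So we may write
$\ell_i=y_ix_i$, where $x_i$ is a word in $\tilde a_1,\dots,\tilde a_g$ and
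$y_i$ is a product of conjugates of the elements $m_j^{\pm1}$. We fix such
expressions, and we let $s$ be the largest number of conjugates that occurs in
one of $y_1,\dots,y_r$. This number depends only on the choices made in $G$.

We have $e(x_i)=0$, so $e(\ell_i)=e(y_i)$. By \eqref{conj} this is a sum of at
most $s$ vectors of the form $\pm x\,e(m_j)$, each of norm at most $\|e(m)\|$.
So we may take $C=s\sqrt r$.
\end{proof}

Assume now that $k>C$. Let $b$ be a cocycle of $\pi_1(N_k)$, pulled back to $G$.
It vanishes at each $m_i^k\ell_i$, so by \eqref{conj}
$$b(\ell)=-k\,b(m).$$
Let $b_0$ be the cocycle of the free group $F$ with $b_0(a_j)=b(\tilde a_j)$,
also pulled back to $G$. Then $b_0(m)=0$. We apply Lemma \ref{recip} to the pair
$b,b_0$ and Lemma \ref{bound} to $b-b_0$, and we obtain
\begin{equation}\label{two}
\langle b(m),b_0(\ell)\rangle=0,\qquad \|b(\ell)-b_0(\ell)\|\leq C\|b(m)\| .
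\end{equation}
It follows that
$$k\|b(m)\|^2=-\langle b(m),b(\ell)\rangle
=-\langle b(m),b(\ell)-b_0(\ell)\rangle\leq C\|b(m)\|^2 .$$
Since $k>C$ we get $b(m)=0$, and therefore $b(\ell)=0$. The elements
$m_i,\ell_i$ normally generate the kernel of $G\to\Gamma$, so $b$ factors
through $\Gamma$.
\end{proof}

\begin{Rem}
If we give up hyperbolicity there is a familiar instance of this construction.
Take $\Gamma=\Z^2$ with its usual presentation, and the standard knot in the
class of the commutator. With a suitable longitude $N_k$ is the circle bundle
over the torus with Euler number $\pm k$. The fiber has infinite order in
$\pi_1(N_k)$, but every cocycle with values in a representation of $\Z^2$
vanishes on it.
\end{Rem}

\section{A tower with a gap in all degrees}

From now on $\Gamma$ is a finitely presented group with property (T). By the
Delorme--Guichardet theorem \cite[Thm 2.12.4]{BHV} this means that every cocycle
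of $\Gamma$, with values in any representation, is a coboundary.

We fix $k\geq k_0$ and we equip $N=N_k$ with its hyperbolic metric. Let
$\widehat N\to N$ be the regular cover with deck group $\Gamma$. For a subgroup
$\Lambda\leq \Gamma$, of finite or infinite index, we set
$$M_\Lambda=\Lambda\backslash\widehat N .$$
This is a connected complete hyperbolic 3-manifold that covers $N$ with degree
$[\Gamma:\Lambda]$.

We recall that on a complete manifold $\Delta$ is essentially self-adjoint on
compactly supported smooth forms. The domain of its closure consists of the
forms $\alpha\in L^2$ with $\Delta\alpha\in L^2$, and for these
$\langle\Delta\alpha,\alpha\rangle=\|d\alpha\|^2+\|d^*\alpha\|^2$.

We pass from Proposition \ref{surgery} to a spectral gap by taking a limit of
representations. Arguments of this kind are standard in the theory of property
(T) (see e.g.\ \cite{Sh}).

\begin{Thm}\label{gap}
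There is a $c>0$ such that for every subgroup $\Lambda\leq\Gamma$ the spectrum
of $\Delta$ on $L^2$ forms of $M_\Lambda$ is contained in $[c,\infty)$ in
degrees $1,2$, and in $\{0\}\cup[c,\infty)$ in degrees $0,3$. If $\Lambda$ has
infinite index it is contained in $[c,\infty)$ in all degrees.
\end{Thm}

\begin{proof}
We treat first degree 1. Suppose that there are subgroups $\Lambda_n$ such that
the manifolds $M_n=M_{\Lambda_n}$ satisfy $\lambda(M_n)<1/n$. We pick a 1-form
$\alpha_n$ on $M_n$, of $L^2$ norm 1, in the spectral subspace of the interval
$[0,1/n]$. It is smooth and
\begin{equation}\label{small}
\|d\alpha_n\|^2+\|d^*\alpha_n\|^2\leq \frac1n,\qquad
\|\Delta^j\alpha_n\|\leq 1\ \text{ for all } j\geq 0 .
\end{equation}

We transfer these forms to a single manifold by making them vector valued. Let
$\cH_n=\ell^2(\Gamma/\Lambda_n)$, with standard basis $\delta_{x\Lambda_n}$, and
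let $\hat\alpha_n$ be the pull-back of $\alpha_n$ to $\widehat N$. We set
$$A_n=\sum_{x\Lambda_n\in\Gamma/\Lambda_n}
(x^{-1})^*\hat\alpha_n\otimes\delta_{x\Lambda_n}.$$
This is well defined because $\hat\alpha_n$ is $\Lambda_n$-invariant. It is
equivariant, that is, $x^*A_n=xA_n$ for $x\in\Gamma$, where on the right $x$
acts on the values. So $|\nabla^jA_n|^2$ descends to a function on $N$. Its
value at $p\in N$ is the sum of $|\nabla^j\alpha_n|^2$ over the points of $M_n$
that lie above $p$. The same applies to $|dA_n|^2$ and $|d^*A_n|^2$. In
particular
\begin{equation}\label{int}
\int_N|A_n|^2=1,\qquad \int_N\bigl(|dA_n|^2+|d^*A_n|^2\bigr)\leq \frac1n .
\end{equation}

\begin{Cl}
For each $j\geq 0$ the functions $|\nabla^jA_n|$ are bounded by a constant that
does not depend on $n$.
\end{Cl}

\begin{proof}
Fix $\rho>0$ smaller than the injectivity radius of $N$. The balls $B(q,\rho)$
in $M_n$, where $q$ runs over the points above a given $p\in N$, are disjoint
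and isometric to the ball of radius $\rho$ in $\Hy^3$. The interior elliptic
estimate for $\Delta^{j+1}$ and the Sobolev inequality on this ball give
$$|\nabla^j\alpha_n|^2(q)\leq C_j\int_{B(q,\rho)}
\bigl(|\alpha_n|^2+|\Delta^{j+1}\alpha_n|^2\bigr),$$
where $C_j$ depends only on $j$ and $\rho$. Summing over $q$ and using
\eqref{small} we get $|\nabla^jA_n|^2(p)\leq 2C_j$.
\end{proof}

By the claim and Taylor's formula, $A_n$ is a smooth $\cH_n$-valued 1-form on
$\widehat N$.

We fix a non-principal ultrafilter $\mathcal U$ on the positive integers and we
let $\cH$ be the ultraproduct of the spaces $\cH_n$. So $\cH$ consists of the
bounded sequences $(v_n)$ with $v_n\in\cH_n$, with the inner product
$\lim_{\mathcal U}\langle v_n,v_n'\rangle$, modulo the sequences of norm $0$. It
is a representation of $\Gamma$. We define an equivariant $\cH$-valued 1-form
$A$ on $\widehat N$ by $A(\xi)=(A_n(\xi))$ for each tangent vector $\xi$.

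By the claim, the remainders in the Taylor expansions of the forms $A_n$ in a
chart are bounded uniformly in $n$. Hence $A$ is smooth, and its derivatives are
given by the sequences of derivatives of the $A_n$. Also by the claim, the
functions $|A_n|^2$, $|dA_n|^2$, $|d^*A_n|^2$ are uniformly bounded and
uniformly Lipschitz on the compact manifold $N$. So along $\mathcal U$ they
converge uniformly to $|A|^2$, $|dA|^2$, $|d^*A|^2$. From \eqref{int} we
conclude that
$$\int_N|A|^2=1,\qquad dA=0,\qquad d^*A=0 .$$

We lift $A$ to the universal cover $\Hy^3$. Since $A$ is closed, integrating it
along paths from a base point gives a smooth map $f:\Hy^3\to\cH$ with $df=A$.
For $x\in\pi_1(N)$ the map $p\mapsto f(xp)-xf(p)$ has differential $x^*A-xA=0$,
so it is a constant, which we call $b(x)$. We have
$$b(xy)=\bigl(f(xyp)-xf(yp)\bigr)+x\bigl(f(yp)-yf(p)\bigr)=b(x)+xb(y),$$
so $b$ is a cocycle of $\pi_1(N)$. By Proposition \ref{surgery} it factors
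through $\Gamma$, and by property (T) there is a $v\in\cH$ with $b(x)=xv-v$.
Replacing $f$ by $f+v$ we may therefore assume that $f(xp)=xf(p)$ for all $x$
and $p$.

The real 1-form $\beta=\langle f,A\rangle$ is then invariant under $\pi_1(N)$,
so it descends to $N$. It satisfies
$$d^*\beta=\langle f,d^*A\rangle-\langle df,A\rangle=-|A|^2 .$$
The integral of $d^*\beta$ over the closed manifold $N$ is $0$, while the
integral of $|A|^2$ is $1$. This contradiction shows that there is a $c>0$ with
$\lambda(M_\Lambda)\geq c$ for all $\Lambda$.

We turn to degree 0. Suppose that the spectrum on functions meets $(0,c)$. Then
there is a function $u\neq 0$ in the spectral subspace of some interval
$[c_1,c_2]\subset(0,c)$. We have $\|du\|^2=\langle\Delta u,u\rangle>0$. The form
$\Delta du=d\Delta u$ is in $L^2$ and
$$\langle\Delta du,du\rangle=\|\Delta u\|^2\leq c_2\langle\Delta u,u\rangle
<c\|du\|^2 .$$
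This contradicts $\lambda(M_\Lambda)\geq c$. So the spectrum on functions lies
in $\{0\}\cup[c,\infty)$. If it contains $0$, then $0$ is an isolated point of
the spectrum and hence an eigenvalue. An eigenfunction $u$ for $0$ has $du=0$,
so it is a non-zero constant in $L^2$. This forces $M_\Lambda$ to have finite
volume, that is, $\Lambda$ to have finite index.

Finally the Hodge star identifies the spectra in degrees $2,3$ with those in
degrees $1,0$.
\end{proof}

\begin{Cor}\label{main}
There is a tower $\dots\to M_2\to M_1\to N$ of finite regular covers of a closed
hyperbolic 3-manifold $N$ which is a Hodge expander. The same manifold $N$ has
an infinite regular cover $\widehat N$ on which $0$ is not in the spectrum of
$\Delta$ on $L^2$ forms of any degree.
\end{Cor}

\begin{proof}
The group $\Gamma=\SL_3(\Z)$ is infinite and finitely presented, and it has
property (T) \cite[\S 1.7]{BHV}. Let $\Lambda_n$ be the kernel of reduction
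modulo $2^n$ and let $M_n=M_{\Lambda_n}$. The volumes of the $M_n$ tend to
infinity and their injectivity radii are at least that of $N$. Now apply Theorem
\ref{gap} to the subgroups $\Lambda_n$ and to the trivial subgroup.
\end{proof}

\begin{Rem}
The spectrum of a Riemannian product consists of sums of points of the spectra
of its factors. Let $T$ be a flat torus of dimension $d-3$. Then
$\widehat N\times T$ is a non-positively curved $d$-manifold, with a cocompact
group of isometries, that does not have $0$ in its spectrum. So bounded geometry
forces $0$ into the spectrum in no dimension $d\geq 3$. Likewise the closed
$d$-manifolds $M_n\times T$ have bounded Betti numbers, and their positive
eigenvalues in all degrees are bounded away from $0$.
\end{Rem}

\begin{Rem}
Shalom \cite[Thm 6.7]{Sh} showed that every discrete group with property (T) is
a quotient $\Gamma/\Lambda$ of a finitely presented group $\Gamma$ with property
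(T). So by Theorem \ref{gap} every infinite discrete group with property (T)
acts freely, properly and cocompactly by isometries on a hyperbolic 3-manifold
that does not have $0$ in its spectrum.
\end{Rem}

Zung \cite{Zu} showed that 3-manifolds with good isoperimetric constants in all
dimensions have large torsion homology. In our examples the torsion can be seen
directly. We may always add the empty word to the relations of $\Gamma$, so the
hypothesis below costs nothing. The constant $C$ is that of Lemma \ref{bound}.

\begin{Prop}\label{torsion}
Suppose that $w_r$ is the empty word and that $k>C+1$. If $\Lambda$ has finite
index $d$, then the finite group $H_1(M_\Lambda;\Z)$ has at least $2^d$
elements.
\end{Prop}

\begin{proof}
The elements $m_i,\ell_i$ are trivial in $\Gamma$, so each of the $r$ solid tori
glued to $X$ has $d$ homeomorphic lifts to $M_\Lambda$. Let $K_1,\dots,K_d$ be
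the cores of the lifts of the last one. It is enough to show that a relation
$\sum z_j[K_j]=0$ with all $z_j\in\{-1,0,1\}$ is trivial.

Given such a relation, we take an integral 2-chain with boundary $\sum z_jK_j$.
Intersection with this chain is an integral cohomology class of degree 1 on the
preimage of $X$. By Shapiro's lemma this class corresponds to a cocycle
$b:G\to\Z[\Gamma/\Lambda]\subset\ell^2(\Gamma/\Lambda)$, and the coordinates of
$b(m_i)$, $b(\ell_i)$ are its values on the lifts of $m_i$, $\ell_i$. The lifts
of $km_i+\ell_i$ bound the meridian discs of the lifted solid tori. Hence
$$b(\ell)=z-k\,b(m),$$
where the last of the $r$ blocks of $z$ has entries $\pm z_j$ and the other
blocks are zero.

We define $b_0$ as in the proof of Proposition \ref{surgery}. The relations
\eqref{two} hold for any cocycle of $G$. Since $\ell_r$ is trivial in $F$ we
have $b_0(\ell_r)=0$. So $b_0(\ell)$ is orthogonal to $z$ as well as to $b(m)$,
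and therefore to $b(\ell)$. It follows that
$$\|b(\ell)\|\leq\|b(\ell)-b_0(\ell)\|\leq C\|b(m)\| .$$
On the other hand $b(m)$ has integer entries and the entries of $z$ are at most
1 in absolute value, so $\|b(\ell)\|\geq (k-1)\|b(m)\|$. As $k-1>C$ we get
$b(m)=0$, then $b(\ell)=0$, and so $z=0$.
\end{proof}

\section{Discussion and further questions}

Our tower does not converge to $\Hy^3$, and no Hodge expander can. Indeed $0$
lies in the spectrum of $\Hy^3$ on 1-forms \cite{Do}, so a manifold that
contains a large embedded hyperbolic ball has small $\lambda$. In particular
$\widehat N$ is not simply connected, and our result does not address the
zero-in-the-spectrum question for universal covers of closed aspherical
manifolds. The manifold $N$ was also built for the purpose, and we do not know
how common its behavior is.

\begin{Qu}
Does every closed hyperbolic 3-manifold have an infinite cover on which $0$ is
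not in the spectrum in any degree?
\end{Qu}

With bounded geometry the order of the torsion in $H_1$ is at most exponential
in the volume, and Proposition \ref{torsion} shows that Hodge expanders can
reach this rate.

\begin{Qu}
Does every Hodge expander satisfy
$$\liminf_{n\to\infty}\frac{\log|H_1(M_n;\Z)|}{\vol(M_n)}>0\,?$$
\end{Qu}

Finally, the proof of Theorem \ref{gap} gives no value for $c$. The size of the
gap matters in \cite{LL}, where irreducible solutions of the Seiberg--Witten
equations on a hyperbolic rational homology sphere are excluded when the first
eigenvalue on coexact 1-forms exceeds 2. We do not know whether this can happen
along an infinite tower.

\end{document}
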